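\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=2.6cm]{geometry}
\setlist[enumerate,1]{label=(\roman*),font=\upshape}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{main}{Main Theorem}
\newtheorem*{thmA}{Theorem A}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\newcommand{\fs}{\mathcal{F}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\foc}{\mathfrak{foc}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Inn}{\mathrm{Inn}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\syl}{\mathrm{Syl}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\gen}[1]{\langle #1\rangle}
\renewcommand{\bar}{\overline}

\begin{document}

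\title[Control of Transfer at the Prime $3$]{Control of Transfer in Saturated Fusion Systems at the Prime $3$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Fusion systems; Transfer; Characteristic subgroups; Quadratic action}

\begin{abstract}
For every odd prime $p$ and every non-trivial finite $p$-group $S$, we construct a non-trivial characteristic subgroup of $S$ whose normalizer controls transfer in all saturated fusion systems on $S$. The case $p=3$ answers a question of Glauberman.
\end{abstract}

\maketitle

\section{Introduction}

We settle the last case of the problem of controlling transfer by a single characteristic subgroup of a Sylow $p$-subgroup. Glauberman found such subgroups for all $p\ge5$, and $\mathrm{Sym}(4)$ shows that there are none for $p=2$. The question for $p=3$ goes back to his lectures of 1971 \cite[\S16]{Gla} and has, to our knowledge, remained open even for finite groups. The answer is positive.

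\begin{main}
Let $p$ be an odd prime, let $S$ be a non-trivial finite $p$-group and let $K(S)$ be the non-trivial characteristic subgroup of $S$ given by Definition~\ref{defK}. Then
\[\foc(\fs)=\foc(N_{\fs}(K(S)))\]
for every saturated fusion system $\fs$ on $S$. In particular, $S\cap G'=S\cap N_G(K(S))'$ for every finite group $G$ with $S\in\syl_p(G)$.
\end{main}

The classical theorems of Burnside, Gr\"un and Hall--Wielandt obtain control of transfer by restricting $S$ or its fusion. So does the theorem of Yoshida \cite{Yos}, by which $N_G(S)$ controls transfer unless $S$ maps onto $C_p\wr C_p$. Alperin and Gorenstein \cite{AG} showed that control by a characteristic subgroup can be tested in $p$-local subgroups.

Glauberman \cite{Gla} then constructed subgroups $K_\infty(S)$ and $K^\infty(S)$ which work without restriction when $p\ge5$; a recent account is \cite{Fla}. D\'iaz, Glesser, Mazza and Park \cite{DGMP} extended his theorem to fusion systems, for the same primes. If $K^\infty(S)$ is not normal in a group $G$ of characteristic $p$, then some $x\in S\setminus O_p(G)$ satisfies $(x-1)^4=0$ on all chief factors in $O_p(G)$. The transfer argument needs $(x-1)^{p-1}=0$, and this is why $p=3$ is left out. For $p\ge 5$ the Main Theorem only supplies another subgroup with a known property. We do not decide whether Glauberman's own subgroups control transfer when $p=3$.

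Standard reductions bring the Main Theorem down to the following statement.

\begin{thmA}
Let $p$ be odd and let $G$ be a finite group with $S\in\syl_p(G)$, $Q=O_p(G)$ and $C_G(Q)\le Q$. Suppose that $S$ lies in a unique maximal subgroup $H$ of $G$, and that $H$ is the stabilizer of a linear character of $Q$. Then $K(S)\trianglelefteq G$.
\end{thmA}

Its three cases are Propositions~\ref{large}, \ref{central} and \ref{noncentral}.

Our strategy comes from van Beek's determination of essential subgroups in \cite{vB}. There, a subgroup is forced into a candidate essential subgroup because it acts too tamely on an invariant chain. Terms of the chain are found with a subgroup modelled on that of Glauberman and Solomon \cite{GS}, and automizers are recognized from a strongly $p$-embedded subgroup and a small module. We use these ideas with $S$ unknown. To define $K(S)$ we relax the Glauberman--Solomon condition to groups of class two, and iterate as Puig does \cite[Appendix B]{BG}. The result is a close relative of $K^\infty(S)$, and the use of critical subgroups in Lemma~\ref{critical} is Glauberman's. The main new step is Proposition~\ref{witness}: the non-quadratic action which obstructs transfer in a quotient of $Q$ can always be seen on an abelian normal subgroup of $Q$.

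The classification of the finite simple groups enters at one point. The proof of Proposition~\ref{embedded}, which is needed only for $p=3$, uses Chermak's list of quadratic pairs, quoted as Theorem~\ref{chermak}. Sections~\ref{prelim}--\ref{se} are independent of the classification.

\section{Preliminaries: Groups and Modules}\label{prelim}

Groups are finite and act on the right. Modules are finite and, unless stated otherwise, over $\F_p$. We use coprime action and the three subgroups lemma as in \cite{Gor}, and follow \cite{AKO} for fusion systems. We write $[V,E;n]$ for the $n$-fold commutator and $\dot z$ for the operator $z-1$ on a module. An element $z$ is \emph{quadratic} on $V$ if $[V,z,z]=1$; this includes trivial action.

\begin{definition}\label{defK}
Let $S$ be a $p$-group and $X\le S$. A subgroup $B\le S$ is \emph{$X$-stable} if it has class at most two, is normalized by $X$, and every element of $X$ which is quadratic on both $B/Z(B)$ and $Z(B)$ centralizes $B/Z(B)$. Put
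\begin{align*}
\sigma_S(X)&=\gen{B\le S\mid B\text{ is $X$-stable}},\\
\alpha_S(X)&=\gen{A\le S\mid A\text{ is abelian and normalized by }X}.
\end{align*}
Set $K_0=S$, $K_{n+1}=\alpha_S(\sigma_S(K_n))$ and $K(S)=\bigcap_n K_n$.
\end{definition}

Both operators reverse inclusions. So the $K_n$ descend, $K(S)=\alpha_S(\sigma_S(K(S)))$, and $K(S)$ contains every $X$ with $X\le\alpha_S(\sigma_S(X))$. The construction commutes with isomorphisms and $Z(S)\le K(S)$. Every abelian subgroup normalized by $X$ is $X$-stable.

\begin{lemma}\label{basic}
Let $S$ be a $p$-group.
\begin{enumerate}
\item If $B$ is $K(S)$-stable, then $K(S)$ is generated by elements which are quadratic on $B$.
\item If $B$ is $X$-stable and normalizes an abelian subgroup $A$ of $X$, then $[A,B,B]=1$.
\item Let $Q\le S$ and let $X$ be generated by abelian normal subgroups of $Q$. If $\sigma_S(X)\le Q$ and $K(S)\le Q$, then $K(S)=K(Q)$.
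\item If $D\trianglelefteq S$ is abelian and $S_0\le S$ contains all elements of $S$ which are quadratic on $D$, then $K(S)=K(S_0)$.
\end{enumerate}
\end{lemma}
\begin{proof}
In (i) we have $K(S)\le\alpha_S(B)$, and each of the abelian subgroups generating $K(S)$ is normalized by $B$. In (ii) we have $[B,A,A]=1$, so $[B,A]\le Z(B)$.

In (iii), $X\le K(Q)$, and $\sigma_S(Y)=\sigma_Q(Y)$ whenever $X\le Y\le Q$. Hence $K(Q)\le\alpha_S(\sigma_S(K(Q)))$, so that $K(Q)\le K(S)$. Now $X\le K(S)\le Q$ gives $K(S)=\alpha_Q(\sigma_Q(K(S)))$, and so $K(S)\le K(Q)$.

In (iv), parts (i) and (ii) give $K(S)\le S_0$ and $\sigma_S(D)\le S_0$, and (iii) applies.
\end{proof}

A $p$-group $Q$ has a \emph{critical subgroup}: a characteristic subgroup $C$ such that $C/Z(C)$ is elementary abelian, $[Q,C]\le Z(C)$ and $C_Q(C)=Z(C)$ \cite[Theorem 5.3.11]{Gor}.

\begin{lemma}\label{critical}
Let $Q\trianglelefteq G$ with $Q\le S\in\syl_p(G)$, let $C$ be a critical subgroup of $Q$, and put $D=Z(C)$ and $L=\alpha_Q(Q)$. Let $M$ be a chief factor of $G$ in $Q$.
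\begin{enumerate}
\item $M$ is isomorphic to a chief factor in $C$, or to a composition factor of $\Hom(V_1,V_2)$ for chief factors $V_1$ in $C$ and $V_2$ in $D$.
\item If $x\in S$ is quadratic on $C/D$ and on $D$, then $[M,x;3]=1$.
\item $C\le L$, and $[M,B;4]=1$ for every $L$-stable subgroup $B$ of $S$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $D=D_0>D_1>\cdots$ be a $G$-chief series of $D$, continued by trivial groups, and let $Q_k$ consist of the $x\in Q$ with $[D_i,x]\le D_{i+k}$ for all $i$. Then $Q_1=Q$, the series ends in $C_Q(D)$, and commutation embeds $Q_k/Q_{k+1}$ in $\bigoplus_i\Hom(D_i/D_{i+1},D_{i+k}/D_{i+k+1})$. It also embeds $C_Q(D)/D$ in $\Hom(C/D,D)$. This proves (i).

If $[V_1,E;a]=0=[V_2,E;b]$, then $[\Hom(V_1,V_2),E;a+b-1]=0$. This gives (ii). For $c\in C$ the group $\gen{c}D$ is abelian and normal in $Q$, so $C\le L$. If $B$ is $L$-stable, then $[C,B]\le B$ gives $[C,B;3]=1$, while $[D,B,B]=1$ by Lemma~\ref{basic}(ii). Hence (iii) holds.
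\end{proof}

For the rest of this section $p=3$. We need the groups generated by two quadratic elements.

\begin{lemma}\label{two}
Let $X=\gen{z,y}\le\GL(V)$, where $z$ and $y$ are quadratic on $V$.
\begin{enumerate}
\item On each non-trivial composition factor of $V$, $X$ induces $\SL_2(3^k)$ for some $k$, or $\SL_2(5)$. In particular, $X$ has no composition factor of prime order greater than $3$.
\item If $z$ lies in a strongly $3$-embedded subgroup $H$ of $X$, then $X\cong\SL_2(3^k)$ or $\SL_2(5)$, and $\dot zg\dot z\in\dot z\,\F_3H$ in $\End(V)$ for all $g\in X$.
\end{enumerate}
\end{lemma}
\begin{proof}
The operator $\kappa=\dot z\dot y+\dot y\dot z$ commutes with $X$, and the algebra generated by $X$ is spanned over $\F_3[\kappa]$ by $1,\dot z,\dot y,\dot z\dot y$. So on each non-trivial composition factor $W_i$ of $V\otimes\bar{\F}_3$, the elements $z$ and $y$ act as $\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}1&0\\ \theta_i&1\end{smallmatrix}\right)$, where $\theta_i\ne0$ is the eigenvalue of $\kappa$. By Dickson's theorem \cite[Theorem 2.8.4]{Gor}, they generate $X_i=\SL_2(\F_3(\theta_i))$, or else $\F_3(\theta_i)=\F_9$ and they generate $X_i\cong\SL_2(5)$. This gives (i).

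In (ii), $O_3(X)=1$ and so $X$ is a subdirect product of the $X_i$. Put $Z=X\cap\prod Z(X_i)$. Then $X/Z$ is the direct product of some non-abelian simple groups and a subdirect product of copies of $\mathrm{Alt}(4)$. As it has a strongly $3$-embedded subgroup, only one factor is present. If this is simple, then $X$ is perfect and $|Z|=2$, by the Schur multipliers. Otherwise $X$ has a normal $3$-complement, so its Sylow $3$-subgroups are cyclic. Then $y$ is conjugate to $z^{\epsilon}$ with $\epsilon=\pm1$, and $\theta_i=-\epsilon$ for all $i$. In both cases $X\cong X_i$ for all $i$, and the $W_i$ are Galois conjugate.

Let $\iota\in H$ be the involution of $X$. On $C_V(\iota)$, $X$ induces a cyclic $3$-group and so $\dot zg\dot z=0$ there. One of the elements $x=zy^{\pm1}$ has trace different from $\pm2$ on $W_1$, and hence has order prime to $3$. So $\kappa=\pm(x+x^{-1}-2)$ is semisimple. It therefore generates a field $k$ on $[V,\iota]$, where $X$ generates the algebra $M_2(k)$. Thus $\dot zg\dot z\in k\dot z$ on $[V,\iota]$. The normalizer of the Sylow $3$-subgroup containing $z$ lies in $H$ and consists of triangular matrices whose diagonal entries span $k$. So $k\dot z\subseteq\dot z\,\F_3H$ on $[V,\iota]$, and we finish by multiplying by $(1-\iota)/2$.
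\end{proof}

The next lemma will produce abelian subgroups inside groups of class two.

\begin{lemma}\label{forms}
Let $X=X_0P$, where $X_0\trianglelefteq X$ and $P$ is a $3$-group, and let $z\in P$. Let $M$ be an irreducible $X$-module and $\mathcal B$ the space of $X_0$-invariant alternating forms on $M$. Suppose that either
\begin{enumerate}
\item $z$ acts non-trivially on $\mathcal B$; or
\item $P=\gen z$ has order $3$ and $z$ is not quadratic on $M$.
\end{enumerate}
Then $M$ has a $P$-submodule on which all members of $\mathcal B$ vanish and $z$ is not quadratic.
\end{lemma}
\begin{proof}
We may assume that $\mathcal B\ne0$. Then $P$ fixes some non-zero $b_0\in\mathcal B$, which is non-degenerate as $M$ is irreducible. By Green's theorem \cite[Theorem 8.11]{Nav}, $M\otimes\bar{\F}_3$ is multiplicity free on $X_0$, so $\End_{X_0}(M)$ is a product of fields. Its self-adjoint elements form a subalgebra $\mathcal E$, and $\mathcal B$ consists of the forms $b_0(ve,v')$ with $e\in\mathcal E$.

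Suppose (i) holds and take $0\ne v\in C_M(P)$. All members of $\mathcal B$ vanish on $v\mathcal E$. Since $v$ generates $M$ under $X_0$, we have $v\mathcal E\cong\mathcal E$ as $P$-modules. If $z$ were quadratic on $\mathcal E$, then $0=(e^2)\dot z^2=2(e\dot z)^2$ for all $e\in\mathcal E$, and $z$ would centralize $\mathcal E$, contrary to (i).

Suppose that (ii) holds and (i) fails. Then every non-zero $b\in\mathcal B$ is $X$-invariant and hence non-degenerate. The operator $\delta=z-z^{-1}$ is skew-adjoint for each $b$, and $\delta^3=0$. Choose $v$ with $v\delta^2\ne0$. The map $b\mapsto b(\,\cdot\,,v\delta^2)$ is injective, so there is $v'\in M$ with $2b(v',v\delta^2)=b(v,v\delta)$ for all $b\in\mathcal B$. For $w=v+v'\delta$ we get $b(w,w\delta)=b(v,v\delta)-2b(v',v\delta^2)=0$ and $w\delta^2\ne0$. The span of $w,w\delta,w\delta^2$ is the required submodule.
\end{proof}

Let $\Sigma$ be a quaternion group of order $8$ with involution $\iota$. A $3$-group on which $\Sigma$ acts is \emph{even} if $\iota$ centralizes it and \emph{odd} if $\iota$ inverts it. The irreducible $\SL_2(3)$-modules have dimensions $1$, $2$ and $3$, and the second is the only odd one. Write $\SL_2(3)=\Sigma\gen t$ with $t$ of order $3$. The module of dimension $3$ has a basis $\tau_1,\tau_2,\tau_3$ and there are $q_1,q_2,q_3\in\Sigma$ of order $4$, with both triples cyclically permuted by $t$, such that $q_i$ fixes $\tau_i$ and inverts the other two basis vectors.

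\begin{lemma}\label{trilinear}
Let $F_1,F_2$ be triadditive maps from a product of three odd groups to an abelian $3$-group, and let $\chi:\Sigma\to\{\pm1\}$ be a non-trivial homomorphism. Let $a_q$, $b_q$ and $c_q$ be the operators on such maps which apply $q\in\Sigma$ to the arguments in positions $(1,2)$, $(1,3)$ and $(2,3)$ respectively. If
\[a_qF_1=F_1,\qquad b_qF_2=F_2,\qquad c_q(F_1-F_2)=\chi(q)(F_1-F_2)\]
for all $q\in\Sigma$, then $F_1=F_2=0$.
\end{lemma}
\begin{proof}
Each of $a,b,c$ is an action of $\Sigma/\gen\iota$. Let $\pi_\psi$ be the projection onto the $\psi$-eigenspace of $c$. For $q$ of order $4$, let $\psi_q$ be the character with kernel $\gen q$. Then $a_qb_q=-c_q$, $a_q\pi_1=\pi_{\psi_q}a_q$ and $b_q\pi_1=\pi_{\psi_q}b_q$. Put $F_0=\pi_1F_1=\pi_1F_2$, so that $\pi_{\psi_q}F_1=a_qF_0$ and $\pi_{\psi_q}F_2=b_qF_0$. It suffices to show that $F_0=0$. Choose $q$ with $\psi_q\ne\chi$. Then $a_qF_0=b_qF_0$, and so $F_0=a_qb_qF_0=-c_qF_0=-F_0$.
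\end{proof}

\begin{lemma}\label{bilinear}
Let $V,V'$ be odd $\SL_2(3)$-modules on which $t$ is quadratic, let $T$ be the irreducible module of dimension $3$ and let $m:T\times V\to V'$ be bilinear and equivariant. Then there is a $\Sigma$-homomorphism $\phi:V\to V'$ with $m(\tau_i,v)=v\phi q_i$ for all $i$ and $v$.
\end{lemma}
\begin{proof}
Let $\omega\in\F_3\Sigma/(1+\iota)\cong M_2(\F_3)$ act as $t$ on the natural module. On $V\oplus V'$ we have $t=\omega\nu$, where $\nu$ commutes with $\Sigma$ and $\nu^3=1$. The equation $t+t^{-1}=2$ reads $(\nu+\nu^{-1}-2)+(\omega-1)(\nu-\nu^{-1})=0$, which forces $\nu=1$. So every $\Sigma$-homomorphism $V\to V'$ commutes with $t$. The three maps $v\mapsto m(\tau_i,v)q_i^{-1}$ are $\Sigma$-homomorphisms and are permuted transitively by $t$. Hence they are equal.
\end{proof}

\section{Groups with Automizer $\SL_2(3)$}\label{sl23}

Throughout this section $R$ is a $3$-group, $\Inn(R)\le\Gamma\le\Aut(R)$, $O=O_3(\Gamma)$ and $\Gamma/O\cong\SL_2(3)$. We assume that $R$ has a unique maximal $\Gamma$-invariant subgroup $N$, that $|R/N|=27$, that every $\Gamma$-chief factor in $N$ has order at most $9$, and that $[N,R]\ne1$. Fix a $3$-element $z\in\Gamma\setminus O$. Our goal, reached in Proposition~\ref{core}, is an abelian $O\gen z$-invariant subgroup on which $z$ is not quadratic.

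Let $\Sigma\in\syl_2(\Gamma)$ have involution $\iota$, and use the Frattini argument to choose $t\in zO$ normalizing $\Sigma$. Put $P=[O,\iota]$. Then $P\gen\iota$ is the normal closure of $\iota$ in $\Gamma$, $P/P'$ is odd, and $\Gamma=C_\Gamma(\iota)P$. Set $R^+=C_R(\iota)$, $N^+=C_N(\iota)$ and $T=[R^+,\Sigma]$. By the assumption on chief factors, $\Sigma$ centralizes $N^+$, and hence every even section of $N$. Write $\bar R=R/Z(R)$.

\begin{lemma}\label{T}
The following hold.
\begin{enumerate}
\item $R^+=T\times N^+$ with $T\cong R/N$. Moreover, $R=\gen{T^O}$ and $N=[R,O]$.
\item If $D_1\le D\le N$ are $\Gamma$-invariant and $D/D_1$ is even, then $[D,R]=[D_1,R]$.
\item $C_{\bar N}(P)$ is odd and $[\bar R,P]\ne1$.
\end{enumerate}
\end{lemma}
\begin{proof}
As $\Sigma$ centralizes the normal subgroup $N^+$ of $R^+$, so does $T$. Also $R^+=TN^+$ covers $R/N$. So $T'\le N^+$ is a quotient of $\Lambda^2(R/N)$, which has no trivial $\Sigma$-constituent. Thus $T$ is abelian, and $T\cap N^+=1$ by coprime action. Since $\Gamma=N_\Gamma(\Sigma)O$, the group $\gen{T^O}$ is $\Gamma$-invariant and so equals $R$. Hence $R=T[R,O]$, and (i) follows.

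In (ii), $D=D_1(D\cap N^+)$. So the centralizer of $D/[D_1,R]$ in $R$ is $\Gamma$-invariant and contains $T$, and is therefore $R$.

By (ii), $\bar N$ has no non-trivial even $\Gamma$-invariant subgroup. So $C_{\bar N}(P\gen\iota)=1$ and $C_{\bar N}(P)$ is odd. If $[\bar R,P]=1$, then $C_{\bar R}(\iota)$ is $\Gamma$-invariant and contains $\bar T$. Then $\bar N$ is even, hence trivial, contrary to $[N,R]\ne1$.
\end{proof}

We choose $\tau_i\in T$ and $q_i\in\Sigma$ as in Section~\ref{prelim}. Let $\widetilde\Gamma=\Gamma/C_O(\bar R)$. By Lemma~\ref{T}(iii) we may choose $U\trianglelefteq\widetilde\Gamma$ inside $\widetilde P$, minimal subject to not being even. Let $Y\ge Z(R)$ be defined by $\bar Y=[\bar R,U]$, so that $1\ne\bar Y\le\bar N$.

\begin{lemma}\label{U}
$U$ is a natural $\SL_2(3)$-module centralized by $O$. Moreover, $\bar Y\le Z(\bar R)$, $[\bar Y,P]=1$ and $\bar Y$ is odd.
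\end{lemma}
\begin{proof}
Every proper $\Gamma$-invariant subgroup of $U$ is even and hence centralized by $P$. This applies to $[U,O]$ and to $U_1=[U,P]$. By minimality $U=[U,\iota]U_1$, so $U/U_1$ is odd. The image of $R$ in $\widetilde\Gamma$ is $R/Z_2(R)$. Its commutator with $U$ is an even $\Gamma$-invariant subgroup of the image of $N$, and so is trivial by Lemma~\ref{T}(ii). Thus $\bar Y\le Z(\bar R)$, and $r\mapsto[r,u]$ is a homomorphism on $\bar R$ for each $u\in U$.

Let $\tau$ be one of the $\bar\tau_i$, and let $\chi$ be the character by which $\Sigma$ acts on $\gen\tau$. Put
\[X_0=\gen{\tau^P},\qquad X_{k}=[X_{k-1},P],\qquad Y_k=[X_k,U][X_{k-1},U_1]\quad(k\ge1).\]
The $Y_k$ are $P$-invariant subgroups of $Z(\bar R)$, and $[U_1,P]=1$. The three subgroups lemma therefore gives $[Y_k,P]=Y_{k+1}$. Elements of $X_1$ induce automorphisms lying in $P$, so $X_k/X_{k+1}$ is abelian for $k\ge1$. Looking at generating commutators, we see that $X_1/X_2$ is odd, while $X_2/X_3$ and $Y_1/Y_2$ are even and so are centralized by $\Sigma$.

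Define triadditive maps $X_1/X_2\times P/P'\times U/U_1\to Y_2/Y_3$ by
\[F_1(n,f,u)=[[n,f],u],\qquad F_2(n,f,u)=[[n,u],f].\]
Expanding $n^{fu}=n^{uf[f,u]}$ shows that $(F_1-F_2)(n,f,u)=[n,[f,u]]$. In particular, the values of $F_1$ and $F_2$ generate $Y_2/Y_3$. By the previous paragraph, $a_qF_1=F_1$ and $b_qF_2=F_2$ in the notation of Lemma~\ref{trilinear}. For $e\in U_1$, the element $[\tau,e]$ of $\bar N$ is fixed by $\iota$ and hence by $\Sigma$, so $[\tau,e^q]=[\tau,e]^{\chi(q)}$. Also $[[\tau^j,f'],e]=[[\tau^j,e],f']$ for $f'\in P$, and the elements $[\tau^j,f']$ generate $X_1$. Thus $c_q(F_1-F_2)=\chi(q)(F_1-F_2)$.

Lemma~\ref{trilinear} now gives $Y_2=Y_3$, and so $Y_2=1$. Then $Y_1$ is an even subgroup of $C_{\bar N}(P)$, and $Y_1=1$ by Lemma~\ref{T}(iii). As $\tau$ varies, we find that $U_1$ centralizes $\bar T$ and hence $\bar R$. So $U_1=1$ and $U$ is odd. By minimality, $U$ is irreducible and centralized by $O$. Finally, $[[\tau,u],f]=[[\tau,f],u]=1$ for $f\in P$. Hence $\bar Y=\gen{[\bar T,U]^O}\le C_{\bar N}(P)$.
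\end{proof}

\begin{proposition}\label{core}
$R$ has an abelian $O\gen z$-invariant subgroup on which $z$ is not quadratic.
\end{proposition}
\begin{proof}
Suppose not. We write $U$, $\bar Y$ and $Z(R)$ additively and put $r\cdot u=[\bar r,u]$. By Lemma~\ref{U} this is a biadditive $\Gamma$-equivariant map $R\times U\to\bar Y$. As $Y\le Z_2(R)$, commutation gives a second such map $\beta:\bar Y\times\bar R\to Z(R)$.

Let $R_0=Z(R^+)=T\times Z(N^+)$, and take $r,s\in R_0$ and $u\in U$. Applying a preimage of $u$ to $[r,s]=1$ gives $\beta(r\cdot u,s)-\beta(s\cdot u,r)+\beta(r\cdot u,s\cdot u)=0$. Comparing this with the same equation for $-u$, we obtain
\begin{equation}\label{sym}
\beta(r\cdot u,s)=\beta(s\cdot u,r)\qquad\text{and}\qquad\beta(r\cdot u,s\cdot u)=0.
\end{equation}
So $\beta(r\cdot u,s\cdot u')$ is alternating in $u,u'$, and is unchanged when an element of $\Sigma\le\SL(U)$ is applied to both of them. Its values lie in $N^+$, because $\bar Y$ is odd, and so are fixed by $\Sigma$. Hence it is also unchanged when an element of $\Sigma$ is applied to both $r$ and $s$. It follows that
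\begin{equation}\label{perp}
\beta(\tau_i\cdot U,s\cdot U)=0\quad\text{if $s\in Z(N^+)$, or if $s=\tau_j$ with $j\ne i$.}
\end{equation}

Put $J=[\bar Y,O]$. Since $O=C_O(\iota)P$ and $P$ centralizes $\bar Y$, we have $\bar Y=R_0\cdot U$ and $J\le Z(N^+)\cdot U$. By \eqref{perp}, $J$ is orthogonal to $T\cdot U$. It is then orthogonal to the $O$-module which $T\cdot U$ generates, namely $\bar Y$. So, again by \eqref{perp}, $\beta$ vanishes on
\[J+\gen{\tau_1\cdot u,\ \tau_2\cdot u^t,\ \tau_3\cdot u^{t^2}}\]
for each $u\in U$. The preimage of this group in $R$ is abelian and invariant under $O\gen t=O\gen z$, so $z$ is quadratic on it. As $u$ varies these groups span $\bar Y$. Hence $t$ is quadratic on $\bar Y/J$.

By Lemma~\ref{bilinear} there is a $\Sigma$-homomorphism $\phi:U\to\bar Y/J$ with $\tau_i\cdot u+J=u\phi q_i$. So $\phi$ is onto and $\bar Y=\tau_i\cdot U+J$ for each $i$. Let $e\in C_O(q_j)$ and $i\ne j$. Then $[\tau_i,e]\in N^+$ is both centralized and inverted by $q_j$, so $e$ centralizes $\tau_i\cdot U$ and $[\bar Y,e]\le[J,O]$. By coprime action, $O$ is generated by $P$ and the groups $C_O(q_j)$. Thus $J=[J,O]$, and $J=0$.

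Finally, let $V=[Y,R]/[Y,R,O]$, which is non-trivial as $\bar Y\ne0$. Since $O$ centralizes $\bar Y$, the map $\bar Y\times\bar R\to V$ induced by $\beta$ vanishes on $\bar Y\times[\bar R,O]$. So $V$ is spanned by the image of $\bar Y\times T$, and is an odd $\SL_2(3)$-module. As $[Y,R]$ is abelian, $t$ is quadratic on $V$. Lemma~\ref{bilinear} gives a surjective $\Sigma$-homomorphism $\psi:\bar Y\to V$ with $\beta(y,\tau_i)=y\psi q_i$ in $V$. Now \eqref{sym}, with $r=\tau_1$ and $s=\tau_2$, reads
\[u\phi\psi q_1q_2=u\phi\psi q_2q_1=-u\phi\psi q_1q_2.\]
So $\phi\psi=0$ and $V=0$, a contradiction.
\end{proof}

\section{Groups with a Strongly $3$-embedded Subgroup}\label{se}

In this section we work under the following assumptions, and prove in Theorem~\ref{key} that $K(S)=K(Q)$.

\begin{hypothesis}\label{hyp}
$Q=O_3(G)$ contains $C_G(Q)$, $H/Q$ is strongly $3$-embedded in $G/Q$, and $S\in\syl_3(H)$. Moreover, $H$ is the stabilizer of a linear character $\lambda$ of a normal subgroup of $G$ contained in $Q$.
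\end{hypothesis}

The hypothesis passes to every subgroup $G_1\not\le H$ which contains $Q$ and an element of $S\setminus Q$, with $H\cap G_1$ in place of $H$. For an abelian $3$-group $V$ on which $G/Q$ acts, put
\[\Delta(V)=\{v\in C_V(H)\mid\tr_H^G(v)=0\}.\]
For $v\in\Delta(V)$ we have
\begin{equation}\label{sum}
v=-\sum_{Hg\ne H}vg,
\end{equation}
and $S/Q$ permutes the cosets $Hg\ne H$ freely.

\begin{lemma}\label{defect}
The following hold.
\begin{enumerate}
\item $\Delta(V)\ne0$ if and only if $\Delta(W)\ne0$ for some composition factor $W$ of $V$.
\item $G$ has a chief factor $M$ in $Q$ with $\Delta(M^*)\ne0$. No element of $S\setminus Q$ is quadratic on $M$, and $[M,E;4]\ne1$ for every $E\le S/Q$ of order at least $9$.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $\widehat E$ for the sum of the elements of $E\le G/Q$, and let $n=|G:H|$, which is prime to $3$. By \eqref{sum}, $\Delta(V)\le V\widehat E$ for all $E\le S/Q$. Applying $\tr_S^H$ gives $\Delta(V)\le V\widehat{H/Q}$. Hence $\Delta(V)=V\xi$, where $\xi=n\widehat{H/Q}-\widehat{G/Q}$. So if $\Delta(V)=0$, then $\Delta$ vanishes on all composition factors. Conversely, a non-zero $v\in\Delta(V)$ has non-zero image in any simple quotient of the submodule it generates. This proves (i).

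The conjugates of $\lambda$ generate a group of characters $V$ with $0\ne n\lambda-\tr_H^G(\lambda)\in\Delta(V)$. Its composition factors are dual to chief factors in $Q$, so $M$ exists by (i). For $E\le S/Q$, the element $\widehat E$ does not annihilate $M^*$, and so does not annihilate $M$. In $\F_3E$ it lies in the square of the augmentation ideal if $E\ne1$, and in the fourth power if $|E|\ge9$.
\end{proof}

\begin{proposition}\label{witness}
Let $z\in S\setminus Q$ with $z^3\in Q$. Then $Q$ contains an abelian normal subgroup of $Q\gen z$ on which $z$ is not quadratic.
\end{proposition}
\begin{proof}
Suppose not. We may replace $G$ by a subgroup which is minimal subject to containing $Q\gen z$ and not lying in $H$. Then $H$ is the only maximal subgroup containing $Q\gen z$, and $G=Q\gen{z,y}$ for a conjugate $y$ of $z$.

\smallskip
\emph{Step 1. Suppose that $z$ is quadratic on a non-trivial irreducible $G$-module $V$. Then $G/C_G(V)\cong\SL_2(3)$, $V$ is unique up to isomorphism, and $G/Q=\Lambda\gen z$ for a $2$-generated normal $2$-subgroup $\Lambda=[\Lambda,z]$.}

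Since $G\ne C_G(V)\gen z$, we have $C_G(V)\le H$, and so $C_G(V)/Q$ is a $3'$-group. In each group of Lemma~\ref{two}(i), the Sylow $3$-normalizers are maximal and every element of order $3$ lies in a subgroup $\SL_2(3)$. As $z$ lies in only one maximal subgroup, $G/C_G(V)\cong\SL_2(3)$. The conjugate elements $z$ and $y$ act as $\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}1&0\\-1&1\end{smallmatrix}\right)$, which determines $V$. Now $G/Q$ has a normal $3$-complement $\Lambda$. A $z$-invariant Sylow $2$-subgroup of $\Lambda$ is not in $H/Q$, so it equals $\Lambda$. Since $G/Q$ is generated by two conjugate elements of order $3$, $\Lambda=[\Lambda,z]$ is generated by the images of $z^{-1}y$ and $(z^{-1}y)^z$.

\smallskip
By Lemma~\ref{defect} we may choose $R\trianglelefteq G$ in $Q$, minimal subject to having a chief factor on which $z$ is not quadratic. Then $R$ has a unique maximal $G$-invariant subgroup $N$, and $z$ is quadratic on all chief factors in $N$ but not on $M=R/N$.

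\smallskip
\emph{Step 2. $[N,R]\ne1$.}

Otherwise commutation is an alternating $G$-equivariant map $M\times M\to R'$. For a contradiction, it is enough to find a $\gen z$-submodule of $M$ on which this map vanishes and $z$ is not quadratic. If $O^3(G)$ centralizes $R'$, then Lemma~\ref{forms}(ii) provides one.

If not, then Step 1 applies. Let $\Lambda_0$ be the image of $\Lambda$ in $\GL(M)$; it also acts on $R'$. Suppose that $z$ centralizes every characteristic abelian subgroup of $\Lambda_0$. Then $\Lambda_0'=\Phi(\Lambda_0)=Z(\Lambda_0)$ by \cite[(24.7)]{Asc}. Being $2$-generated, $\Lambda_0$ is then quaternion of order $8$ and $M$ is the natural $\SL_2(3)$-module, on which $z$ is quadratic. So instead $\Lambda_0$ has an abelian subgroup $X_0=[X_0,z]\ne1$. As $X_0\gen z$ is a Frobenius group, $[W,X_0]$ is a free $\gen z$-module for every $X_0\gen z$-module $W$. But $z$ is quadratic on the abelian group $R'$, so $X_0$ centralizes $R'$. Now apply Lemma~\ref{forms}(ii) to an irreducible $X_0\gen z$-submodule of $[M,X_0]$.

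\smallskip
\emph{Step 3. The contradiction.}

Let $G_0$ be the intersection of the centralizers of the chief factors in $N$. Then $O^3(G_0)$ centralizes $N$, and hence so does $[R,O^3(G_0)]$. By Step 2, $[R,O^3(G_0)]\le N$, and so $O^3(G_0)$ centralizes $R$. In particular $G_0\ne G$. By Step 1, $G/G_0\cong\SL_2(3)$ and $G_0=QO^3(G_0)$. Thus $R$ and $\Gamma=\Aut_G(R)$ satisfy the assumptions of Section~\ref{sl23} with $O=\Aut_Q(R)$, and Proposition~\ref{core} gives the required subgroup.
\end{proof}

The subgroup found here need not be normal in $S$. The next proposition shows that, in the one case where this matters, it is normalized by $K(S)$. Fix a critical subgroup $C$ of $Q$ and put $D=Z(C)$.

\begin{proposition}\label{cyclic}
Suppose that $z\in S\setminus Q$ is quadratic on $C/D$ and on $D$. Then $z^3\in Q$, and $Q\gen z$ contains every element of $S$ which is quadratic on $D$.
\end{proposition}
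\begin{proof}
Let $V$ be the direct sum of the trivial module and the chief factors of $G$ in $C$. By Lemma~\ref{critical}(i), $G/Q$ is faithful on $V$, so $z^3\in Q$. We work in $G/Q$ and first show that $\gen z$ is weakly closed in $S/Q$. Otherwise $z$ has a conjugate $w\in S/Q$ such that $E=\gen{z,w}$ is elementary abelian of order $9$.

By Lemmas~\ref{critical}(i) and \ref{defect}, there is a non-zero $\mu\in\Delta(\End(V))$. The sum of the conjugates of $\eta\in\End(V)$ under $\gen z$ is $\dot z\eta\dot z$, and likewise for $w$. So \eqref{sum} shows that $\mu\in\End(V)\dot z$, that $\mu\dot w=0$, and that $-\mu$ is a sum of terms
\[\dot w\dot z\,g^{-1}\mu g\,\dot z\dot w\qquad(g\notin H).\]
Consider one such term and let $X=\gen{z,z^g}$. The Sylow $3$-subgroups of $X$ containing $z$ and $z^g$ fix only the cosets $H$ and $Hg$ respectively. By Sylow's theorem, we may change the coset representative so that $g\in X$. Lemma~\ref{two}(ii) gives $h\in\F_3H$ with $\dot zg\dot z=\dot zh$. Then $\mu g\dot z\dot w=\mu h\dot w=h\mu\dot w=0$. So $\mu=0$, a contradiction.

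Let $V_0$ be the direct sum of the chief factors in $D$ and put $G_0=C_G(V_0)$. The chief factors of $G_0\gen z$ in $D$ are central, so $z$ is quadratic on all its chief factors in $Q$, by Lemma~\ref{critical}(i). By Lemma~\ref{defect}(ii), this group cannot satisfy Hypothesis~\ref{hyp}. Hence $G_0\le H$, and $G_0/Q$ is a $3'$-group. So $\gen z$ remains weakly closed in $G/G_0$.

Let $x\in S\setminus Q$ be quadratic on $D$, and take $g\notin H$. By Lemma~\ref{two}(ii), the image of $\gen{x,z^g}$ in $G/G_0$ is $\SL_2(3^k)$ or $\SL_2(5)$. Weak closure excludes $k\ge2$. So $\gen x$ and $\gen z$ are conjugate in $G/G_0$, hence equal there, and $x\in Q\gen z$.
\end{proof}

\begin{theorem}\label{key}
Under Hypothesis~\ref{hyp}, $K(S)=K(Q)$.
\end{theorem}
\begin{proof}
Put $L=\alpha_Q(Q)$ and let $B\le S$ be $L$-stable. By Lemmas~\ref{critical}(iii) and \ref{defect}(ii), $|BQ/Q|\le3$. If $B\not\le Q$, then Proposition~\ref{witness} gives an abelian subgroup $A\le L$, normalized by $B$, with $[A,B,B]\ne1$. This contradicts Lemma~\ref{basic}(ii). So $\sigma_S(L)\le Q$, and by Lemma~\ref{basic}(iii) it remains to prove that $K(S)\le Q$.

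If no element of $S\setminus Q$ is quadratic on both $C/D$ and $D$, then $C$ is $S$-stable and Lemma~\ref{basic}(i) gives $K(S)\le Q$. Otherwise let $z$ be such an element. Then $K(S)\le Q\gen z$, by Proposition~\ref{cyclic} and Lemma~\ref{basic}(i) applied to $D$. Suppose that $K(S)\not\le Q$. Then some $w\in Q\gen z\setminus Q$ lies in an abelian subgroup normalized by $\sigma_S(K(S))$. Every abelian normal subgroup of $Q\gen w=Q\gen z$ is $K(S)$-stable, so $w$ is quadratic on it. This contradicts Proposition~\ref{witness}.
\end{proof}

\section{Groups with a Unique Maximal Overgroup of $S$}

We now prove Theorem A. To reach Hypothesis~\ref{hyp} we use the following consequence of the classification of quadratic pairs in \cite{Che1,Che2}.

\begin{theorem}[Chermak]\label{chermak}
Let $V$ be a faithful irreducible $\F_3X$-module and let $A$ be an elementary abelian $3$-subgroup with $[V,A,A]=0$ and $X=\gen{A^X}$. Suppose that $F^*(X)$ is quasisimple or that $X$ has no components. Suppose also that $\bar X=X/O_{3'}(X)$ is almost simple, with socle not isomorphic to a group of Lie type in characteristic $3$. Then $|A|=3$ and one of the following holds:
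\begin{enumerate}
\item $\bar X\cong\mathrm{Alt}(n)$ with $n=5$ or $n\ge7$, and $\bar A$ is generated by a $3$-cycle;
\item $\bar X\cong\mathrm{PGU}_n(2)$ with $n\ge5$, and $\bar A$ is generated by a pseudo-reflection;
\item $\bar X\cong\mathrm{Sp}_{2n}(2)$ with $n\ge3$ or $\Omega^{\pm}_{2n}(2)$ with $n\ge4$, and $\bar A$ has a $2$-dimensional commutator space on a natural module; or
\item $\bar X\cong\mathrm G_2(4)$, $\mathrm J_2$, $\mathrm{Suz}$ or $\mathrm{Co}_1$, and $C_{\bar X}(\bar A)\cong\SL_3(4)$, $3.\mathrm{Alt}(6)$, $3.\mathrm{PSU}_4(3)$ or $3.\mathrm{Suz}$ respectively.
\end{enumerate}
\end{theorem}

In each case $N_{\bar X}(\bar A)$ is a maximal subgroup of $\bar X$ and $O_3(N_{\bar X}(\bar A))=\bar A$; see \cite{Atlas,KL}.

\begin{proposition}\label{embedded}
Let $V$ be a faithful irreducible $\F_3X$-module, and let $P\ne1$ be a $3$-subgroup of $X$ generated by quadratic elements. If $P$ lies in a unique maximal subgroup $H$ of $X$, then $H$ is strongly $3$-embedded in $X$.
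\end{proposition}
\begin{proof}
As $O_3(X)=1$, $H$ contains the normalizer of a Sylow $3$-subgroup. Let $F$ be the core of $H$ and $\bar X=X/F$. By the Frattini argument, every $P$-invariant Sylow subgroup of $F$ is normal in $X$. So $F$ is a $3'$-group, and then it is nilpotent. It suffices to show that distinct Sylow $3$-subgroups of $\bar X$ intersect trivially. If $\bar L=L/F$ is a minimal normal subgroup of $\bar X$, then $X=LP$. Here $\bar L$ is not a $3$-group, as otherwise $P\le H=F$. So $O_3(\bar X)=1$ and $P$ is faithful on $\bar L$.

We first record what happens if $P$ is non-abelian. Choose non-commuting quadratic elements $z,w\in P$ with $\gen{z,w}$ minimal. Then $\gen{z,z^w}$ and $\gen{w,w^z}$ are abelian, so $c=[z,w]$ commutes with $z$ and $w$. The conjugates $x=zc^{\pm1}$ of $z$ satisfy $x+x^{-1}=2$. Adding and subtracting these equations, and arguing likewise with $w$, gives
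\begin{equation}\label{nine}
\dot c^2=\dot z\dot c=\dot w\dot c=0.
\end{equation}
In particular, $A=\gen{z,c}$ has order $9$ and $[V,A,A]=0$.

Suppose that $L$ is a $3'$-group, and that $P$ is non-abelian. As $L=\gen{C_L(a)\mid1\ne a\in A}$, we may replace $z$ by a $\gen w$-conjugate so that $L_1=[C_L(z),c]\ne1$. By \eqref{nine}, $c$ centralizes $V\dot z$ and $V/C_V(z)$, and hence so does $L_1$. Thus $V_1=[V,L_1]\le C_V(z)$. For $v\in V_1$, the vector $vw$ is fixed by $zc$, so $v\dot c=vw\dot c=-vw\dot z$ lies in $V_1\cap C_V(L_1)=0$. Then $L_1=[L_1,c]$ centralizes $V_1$, which is absurd. So $P$ is abelian. Now $C_L(x)\le H$ for all $1\ne x\in P$, so $P$ is cyclic by coprime action. Hence $P$ is a Sylow subgroup of order $3$, and we are done.

Otherwise $\bar L$ is a product of non-abelian simple groups of order divisible by $3$, permuted transitively by $P$. Let $z\in P$ be quadratic. By Lemma~\ref{two}(i) and the Baer--Suzuki theorem,
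\begin{equation}\label{odd}
\text{$\bar z\in O_3(Y)$ for every solvable subgroup $Y\le\bar X$ of odd order containing $\bar z$.}
\end{equation}
If $z$ moved a simple factor, it would normalize but not centralize an $r$-subgroup of $\bar L$ for some prime $r\ge5$, contrary to \eqref{odd}. So $\bar L$ is simple and $\bar X$ is almost simple.

Suppose that $\bar L$ is of Lie type in characteristic $3$. If its rank is at least two, then $P$ has at least two orbits on the nodes of the diagram. The corresponding parabolic subgroups are proper, $P$-invariant and generate $\bar L$, which is impossible. So the rank is one. If $\bar L\cong{}^2\mathrm G_2(3)'$, then $\bar X\le{}^2\mathrm G_2(3)$ and we are done. In the other cases, an element of order $3$ in $\bar P\setminus\bar L$ forces the field order to be a cube $q^3$. It acts non-trivially on the subgroup of order $q^2+q+1$ of $B/O_3(B)$, where $B$ is a $P$-invariant Borel subgroup. By \eqref{odd}, such an element is not the image of a quadratic one. So $\bar X=\bar L$, and distinct Sylow $3$-subgroups intersect trivially.

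Finally, suppose that $\bar L$ is not of Lie type in characteristic $3$. Let $L_0$ be the last term of the derived series of $L$. As $F$ is solvable, $L_0$ lies in every subnormal subgroup of $L$ which covers $\bar L$. Let $1\ne A\le P$ satisfy $[V,A,A]=0$. Then $L_0A=\gen{A^{L_0}}$, and the kernel of $L_0A$ on an irreducible submodule of $V$ lies in $F$. In the induced group, either there are no components or the image of $L_0$ is quasisimple and is the generalized Fitting subgroup. So Theorem~\ref{chermak} applies to every such $A$.

By \eqref{nine}, $P$ is abelian. Moreover, $\bar X$ is one of the listed groups. For each quadratic $1\ne z\in P$ we obtain $\bar H=N_{\bar X}(\gen{\bar z})$ and $\gen{\bar z}=O_3(\bar H)$. Hence $|P|=3$, and $X$ is generated by $P$ and any conjugate of $P$ outside $H$. Lemma~\ref{two}(i) completes the proof.
\end{proof}

For the rest of the section we assume the hypotheses of Theorem A, with $H$ the stabilizer of $\lambda$. Let $C$ be a critical subgroup of $Q$, $D=Z(C)$ and $L=\alpha_Q(Q)$. The first lemma is the Hall--Wielandt argument.

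\begin{lemma}\label{HW}
$G$ has a chief factor $M$ in $Q$ with $[M,x;p-1]\ne1$ for all $x\in S\setminus Q$.
\end{lemma}
\begin{proof}
The character $|G:H|\lambda-\tr_H^G(\lambda)$ is non-zero. Let $M^*$ be a simple quotient of the module it generates, and let $v\ne0$ be its image. Then $v$ is fixed by $H$ and $\tr_H^G(v)=0$. Let $W$ be generated by the $x\in S$ with $\dot x^{p-1}=0$ on $M^*$, and suppose that $W>Q$. Since $W$ is weakly closed in $S$ and not normal in $G$, we have $N_G(W)\le H$. Hence $W\not\le H^g$ for $g\notin H$.

For such $g$ put $T=S\cap H^g$, and let $T_1$ be a maximal subgroup of $TW$ containing $T$. One of the generators $x$ of $W$ lies outside $T_1$, so $\tr_{T_1}^{TW}=\dot x^{p-1}=0$. Thus $\tr_T^S(vg)=0$. Summing over the $S$-orbits on the cosets of $H$ gives $\tr_H^G(v)=v$, a contradiction.
\end{proof}

\begin{proposition}\label{large}
If $p\ge5$, then $K(S)=K(Q)$.
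\end{proposition}
\begin{proof}
By Lemmas~\ref{critical} and \ref{HW}, $\sigma_S(L)\le Q$ and no element of $S\setminus Q$ is quadratic on both $C/D$ and $D$. So $C$ is $S$-stable, and parts (i) and (iii) of Lemma~\ref{basic} apply.
\end{proof}

\begin{proposition}\label{central}
If $p=3$ and $O^3(G)$ centralizes $D$, then $K(S)=K(Q)$.
\end{proposition}
\begin{proof}
Let $M$ be as in Lemma~\ref{HW}. By Lemma~\ref{critical}(i) we may choose $R\trianglelefteq G$ in $C$, minimal subject to having a chief factor isomorphic to $M$ or $M^*$. This factor is the only irreducible quotient of $R$. If $R$ is abelian, then Lemma~\ref{basic} gives $K(S)\le Q$, $\sigma_S(L)\le Q$ and hence the result.

Suppose that $R$ is non-abelian, and let $R_1/Z(R)$ be a chief factor in $R$. Commutation pairs $R_1/Z(R)$ non-trivially with $R$ into a chief factor in $D$, which is central. So $R_1/Z(R)$ is dual to an irreducible quotient of $R$, and $R_1=R$ by minimality. Thus $R/Z(R)\cong M$ or $M^*$. It follows that $R$ is $S$-stable and $K(S)\le\alpha_S(R)\le Q$.

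Let $B$ be $L$-stable. If $B$ does not centralize $R'$, then Lemma~\ref{forms}(i), with $X_0=O^3(G)$ and $P=S$, gives an abelian normal subgroup $A$ of $S$ in $R$ with $[A,B,B]\ne1$. This contradicts Lemma~\ref{basic}(ii). Hence $[B,R,R]\le R'\cap B\le Z(B)$. Also $Z(B)\le\alpha_S(R)\le Q$, so $[Z(B),R,R]=1$. Stability now gives $[B,R]\le Z(B)$. Then $[R,B,B]=1$ and $B\le Q$. Lemma~\ref{basic}(iii) finishes the proof.
\end{proof}

\begin{proposition}\label{noncentral}
If $p=3$ and $O^3(G)$ does not centralize $D$, then $K(S)\trianglelefteq G$.
\end{proposition}
\begin{proof}
Let $S_0$ be generated by $Q$ and the elements of $S$ which are quadratic on $D$. It is weakly closed in $S$, so Lemma~\ref{basic}(iv) gives $K(T)=K(S_0)$ for every $3$-subgroup $T$ of $G$ containing $S_0$. We may therefore assume that $S_0>Q$, and then $N_G(S_0)\le H$.

Choose $G_1$ minimal subject to $S_0\le G_1\not\le H$. Put $H_1=H\cap G_1$ and $Q_1=O_3(G_1)$, and let $S_0\le T\in\syl_3(G_1)$. Then $T\le H_1$, and $H_1$ is the only maximal subgroup of $G_1$ containing $S_0$. By the Frattini argument, the core $F$ of $H_1$ in $G_1$ is a $3'$-group modulo $Q_1$. Weak closure gives $S_0\not\le Q_1$, and so $S_0\not\le F$.

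Since $C_G(D)S\ne G$, we have $C_G(D)\le H$, whereas $O^3(G_1)\not\le H$. So $G_1$ has a non-central chief factor $V$ in $D$. As $C_{G_1}(V)S_0\ne G_1$, we have $C_{G_1}(V)\le F$. Proposition~\ref{embedded}, applied to $G_1/C_{G_1}(V)$, shows that $H_1/Q_1$ is strongly $3$-embedded in $G_1/Q_1$. Thus $G_1$ satisfies Hypothesis~\ref{hyp}. By Theorem~\ref{key}, $K(S)=K(T)=K(Q_1)$ is normal in $\gen{S,G_1}=G$.
\end{proof}

\section{Transfer in Saturated Fusion Systems}

We deduce the Main Theorem by the reductions of \cite{AG,Gla,DGMP}. Call a linear character $\lambda$ of $S$ \emph{$\fs$-invariant} if $\lambda(x\varphi)=\lambda(x)$ for every morphism $\varphi$ of $\fs$ and every $x$ in its domain. The focal subgroup $\foc(\fs)$ is the intersection of the kernels of these characters.

\begin{proof}[Proof of the Main Theorem]
Let $\fs$ be a counterexample with $|S|$ minimal and, subject to this, with as few morphisms as possible. Then some linear character $\lambda$ of $S$ is invariant under $N_\fs(K(S))$ but not under $\fs$. By minimality, $\lambda$ is invariant under every proper saturated subsystem on $S$. Put $Q=O_p(\fs)$. As $K(S)$ is not normal in $\fs$, we have $Q<S$.

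\smallskip
\emph{Step 1. $Q\ne1$.}

By the Alperin--Goldschmidt theorem, there is a fully normalized $P\ne1$ such that the restriction of $\lambda$ to $T=N_S(P)$ is not $N_\fs(P)$-invariant. Choose $P$ with $|T|$ maximal. By the same theorem, every morphism whose domain has order greater than $|T|$ preserves $\lambda$. Suppose that $P$ is not normal in $\fs$. By minimality, $\lambda|_T$ is not invariant under the normalizer of $K(T)$ in $N_\fs(P)$. So $T<S$, and hence $T<N_S(K(T))$. Choose $\psi\in\Hom_\fs(N_S(K(T)),S)$ with $K(T)\psi$ fully normalized. As $\psi$ preserves $\lambda$, the subgroup $K(T)\psi$ contradicts the choice of $P$.

\smallskip
\emph{Step 2. $\Aut_\fs(Q)$ does not fix $\lambda|_Q$.}

By \cite[Proposition 5.5]{BLO} there are subgroups $P_i\le S$ and morphisms $\varphi_i\in\Hom_\fs(P_i,S)$ with the following properties. The number $m=\sum_i|S:P_i|$ is prime to $p$, and the product $\lambda^*$ of the transfers to $S$ of the characters $x\mapsto\lambda(x\varphi_i)$ of $P_i$ is $\fs$-invariant.

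Suppose that $\Aut_\fs(Q)$ fixes $\lambda|_Q$. The transfer of $x\in Q$ into $P_i$ is a product of $S$-conjugates of powers of $x$, so $\lambda^*(x)=\lambda(x)^m$. Hence $\lambda^m/\lambda^*$ is a character of $S/Q$ which is not $\fs/Q$-invariant. Let $P/Q=K(S/Q)$. Since $P>Q$, the subsystem $N_\fs(P)$ on $S$ is proper. So $\lambda^m/\lambda^*$ is invariant under $N_\fs(P)/Q=N_{\fs/Q}(K(S/Q))$. By Step 1, this contradicts the minimality of $|S|$.

\smallskip
\emph{Step 3. The contradiction.}

Every element of $\Aut_\fs(Q)$ extends to an $\fs$-automorphism of $QC_S(Q)$. By Step 2, $N_\fs(QC_S(Q))$ is not a proper subsystem, so $C_S(Q)\le Q$. The model theorem \cite[Theorem I.4.9]{AKO} gives a group $G$ with $S\in\syl_p(G)$, $\fs=\fs_S(G)$, $Q=O_p(G)$ and $C_G(Q)\le Q$. The stabilizer $H$ of $\lambda|_Q$ is a proper subgroup by Step 2. Every proper subgroup of $G$ containing $S$ has a smaller fusion system, and so lies in $H$. Theorem A now gives $K(S)\trianglelefteq G$. Thus $\fs=N_\fs(K(S))$, a contradiction.

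The statement for finite groups follows from the focal subgroup theorem.
\end{proof}

\end{document}
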